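\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\cs}{{\C^\times}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
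\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\IH}{I\! H^*_\bG(X;\C)}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ker}{\operatorname{Ker}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\QHpol}{QH_{\operatorname{pol}}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\Large\bf Intersection cohomology and quantum corrections\\
for symplectic resolutions}
\bigskip

{\small
\begin{quote}
\noindent{\em Abstract.}
We prove that the intersection cohomology of the base of a conical symplectic resolution consists of exactly those classes on the resolution whose product with an ample divisor has no quantum correction. This follows from a positivity theorem for reduced Gromov--Witten invariants, which holds for all symplectic resolutions, conical or not. As an application, we prove a module version of a conjecture of McBreen and Proudfoot for every conical resolution with primitive roots.
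\end{quote}}

\section{Introduction}
Fix a conical symplectic resolution $Y\to X$. The decomposition theorem exhibits the intersection cohomology of $X$ as a summand of the cohomology of $Y$. McBreen and Proudfoot conjectured that this summand can be extracted from the quantum product, and they proved it when $Y$ is hypertoric \cite{MP}. Here we show that the quantum product determines intersection cohomology for every $Y$: if $D$ is an ample divisor, then an equivariant class $a$ lies in intersection cohomology if and only if $D*a=D\cup a$ (Theorem \ref{main}). Phrased in terms of reduced Gromov--Witten invariants, the result does not need the conical hypothesis. In particular, it applies to birational contractions of projective hyperk\"ahler manifolds.

The model for such a statement is the Springer resolution. Borho and MacPherson identified the intersection cohomology sheaf of the nilpotent cone with the Weyl group invariants in the Springer sheaf \cite{BM}. Braverman, Maulik, and Okounkov showed that the quantum corrections are built from the operators $1-s_\alpha$ \cite{BMO}. These two facts fit together because reflections generate the Weyl group. For a general resolution, the group algebra is replaced by the convolution algebra of the Steinberg variety. The quantum corrections still lie in this algebra, but there is no evident reason for them to detect every summand supported on the singular locus.

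Explicit formulas for the corrections are known for several other families, including Hilbert schemes of points in the plane \cite{OP}, quiver varieties \cite{MO}, hypertoric varieties \cite{MS}, and slices in the affine Grassmannian \cite{Dan}. The conjecture of McBreen and Proudfoot has also been related to symplectic duality \cite{KMP} and to Gaudin algebras \cite{IKR}. Our argument uses no explicit formula, Hamiltonian torus action, or presentation of $Y$ as a quotient.

The recipe proposed in \cite{MP} is to specialize the quantum parameter to $q=1$, where the corrections are expected to have a pole. One pole is not enough to see all of the singularities in general (Example \ref{hilb}), so we instead study the value at $q=\infty$, which accounts for all poles at once. We prove that this value exists and is positive definite on the complement of intersection cohomology (Theorem \ref{positivity}). There are two steps. We first identify the value with the failure of a certain flop to preserve cup products; this requires us to prove that the corrections are rational functions, as predicted in \cite{BMO,Ok}. We then show that this failure is definite, using the Hodge--Riemann relations on a singular variety that contains both sides of the flop.

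When the corrections have the shape considered in \cite[2.9]{MP}, with primitive roots, all of the poles pass through $q=1$. In that case we show that specializing the module generated by divisors gives exactly intersection cohomology (Theorem \ref{specialization}). This proves the original conjecture if, in addition, divisors generate the quantum ring. We do not obtain a ring structure on intersection cohomology without such a hypothesis; see Section \ref{sec:comparison}.

We state our results in Section \ref{sec:statement} and prove them in Sections \ref{sec:conical} and \ref{sec:consequences}. The Hodge-theoretic step involves neither curves nor symplectic forms, and appears in an appendix that can be read on its own.

\section{Statement of the results}\label{sec:statement}
This section fixes notation and states the three main theorems. Varieties are defined over $\C$. Sheaves and cycles have real coefficients, and $\IC$ is normalized to be the constant sheaf in degree zero on the smooth locus.

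\subsection{BBD decomposition}\label{sec:bbd}
A {\bf symplectic resolution} is a projective birational map $\pi:Y\to X$ from a smooth symplectic variety to a normal quasi-projective variety. It is {\bf conical} if $X$ is affine and $\pi$ is equivariant for an action of $\cs$ that contracts $X$ to a point and scales the symplectic form with positive weight. Let $n:=\dim Y$, and let $\Sigma$ be the singular locus of $X$. The map $\pi$ is an isomorphism away from $\Sigma$, and it is semismall \cite[2.11]{Kal}. We therefore have a canonical decomposition
$$R\pi_*\R\;=\;\IC_X\oplus\,\cK,$$
where $\cK[n]$ is a semisimple perverse sheaf supported on $\Sigma$.

Let $Z_1,\ldots,Z_r$ be the $n$-dimensional components of $Y\times_XY$ other than the diagonal, and let $\sI$ be their span. Convolution identifies $\sI$ with $\End(\cK)$ \cite[\S 8.9]{CG}; in particular, $\sI$ is a semisimple algebra with a unit of its own. The sheaf $\cK$ is determined by local systems on strata $S\subset\Sigma$ of even codimension $2c$, with stalks $H^{2c}(\pi^{-1}(x);\R)$. Poincar\'e duality gives each of them a definite form of sign $(-1)^c$ \cite{dCM}, and the adjoint of $e\in\sI$ is the transposed cycle $e^\dagger$. We call $e$ {\bf nonnegative} if it is self-adjoint with nonnegative eigenvalues on all of these stalks, or equivalently if $e=b^\dagger b$ for some $b\in\sI$. We call $e$ {\bf positive} if it is also invertible in $\sI$.

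In the conical case, let $G$ be a connected reductive group with a Hamiltonian action on $Y$ commuting with $\cs$. Put $\bG:=G\times\cs$ and $H:=H^*_\bG(Y;\C)$. This is a free module over $H^*_\bG(*;\C)$, and by \cite[2.3]{MP} we have
\begin{equation}\label{decomposition}
H=\IH\oplus H',\qquad \IH=\bigcap_{a=1}^r\Ker[Z_a],\qquad H':=\sum_{a=1}^r\Im[Z_a].
\end{equation}
The same decomposition holds nonequivariantly for any symplectic resolution. An invertible element of $\sI$ acts with kernel the first summand and image the second.

\subsection{Quantum corrections}
For each nonzero class $\beta$ of curves contracted by $\pi$, the space $\Mbar_{0,2}(Y,\beta)$ carries a reduced virtual class of dimension $n$ \cite[\S 4]{BMO}. Its pushforward under the two evaluation maps is an element $L_\beta\in\sI$. For a divisor class $D$, let
$$Q_D:=\sum_{\beta\neq 0}(D,\beta)\,q^\beta L_\beta.$$
If $Y$ is conical and $\hbar$ is the weight of the symplectic form, then quantum multiplication by an equivariant lift of $D$ is given by \cite[\S 4]{BMO}
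\begin{equation}\label{product}
D*a\;=\;D\cup a+\hbar\,Q_D(a).
\end{equation}
If $D$ is relatively ample, the substitution $q^\beta=s^{(D,\beta)}$ gives a series $Q_D(s)\in s\,\sI[[s]]$.

\begin{theorem}\label{positivity}
Let $Y\to X$ be a symplectic resolution and $D$ a relatively ample divisor. Then $Q_D(s)$ is the expansion of a rational function that is regular at infinity, and $Q_D(\infty)$ is a positive element of $\sI$.
\end{theorem}

Our description of intersection cohomology is a formal consequence.

\begin{theorem}\label{main}
Let $Y\to X$ be a conical symplectic resolution and $D$ an ample divisor.
\begin{enumerate}
\item We have $\IH=\{a\in H\mid D*a=D\cup a\}$ and $H'=\sum_\beta\Im(L_\beta)$.
\item A class $a$ lies in $\IH$ if and only if $Q_D(s)a$ has no poles. The images of the coefficients of the principal parts of $Q_D(s)$ span $H'$.
\end{enumerate}
For an arbitrary symplectic resolution, $I\! H^*(X;\C)=\bigcap_\beta\Ker(L_\beta)\subset H^*(Y;\C)$.
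\end{theorem}

\begin{proof}
By Theorem \ref{positivity}, $Q_D(s)$ is the sum of $Q_D(\infty)$ and its principal parts. Setting $s=0$ shows that $Q_D(\infty)$ lies in the span of the coefficients of the principal parts. These coefficients lie in the span of the Taylor coefficients at $0$, hence in the span of the $L_\beta$. Both spans are thus subspaces of $\sI\otimes\C$ containing an invertible element, so each has the same common kernel and total image as $\sI$. Now apply \eqref{decomposition} and \eqref{product}, noting that $H$ has no $\hbar$-torsion.
\end{proof}

\begin{example}
For $Y=T^*\PP^1$ and $D$ of degree one, we have $Q_D(s)=\frac{s}{1-s}[\PP^1\times\PP^1]$. The zero section has self-intersection $-2$, so $Q_D(\infty)$ acts on $\cK$ by $2$. For the Springer resolution, the formula of \cite{BMO} gives $Q_D(\infty)=\sum_{\alpha>0}(D,\alpha^\vee)(1-s_\alpha)$.
\end{example}

\begin{example}\label{hilb}
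For the Hilbert scheme of points in $\C^2$, the summands of $R\pi_*\R$ are indexed by partitions $\lambda$. Let $D$ be the ample generator and put $u=-s$. By \cite{OP}, $Q_D(s)$ acts on the summand $\lambda$ by
$$\sum_i\left(\frac{\lambda_i^2\,u^{\lambda_i}}{u^{\lambda_i}-1}-\frac{\lambda_i\,u}{u-1}\right).$$
The value at infinity is $\sum\lambda_i(\lambda_i-1)$, which vanishes only on the summand $\IC_X$. For $\lambda=(3)$ there is no pole at $s=\pm1$. Thus part (2) of Theorem \ref{main} would be false if we used only the poles at these points.
\end{example}

\subsection{Specialization}
Let $Y$ be conical. We say that $Y$ has {\bf primitive roots} if there are a finite set $\Delta$ of primitive effective curve classes, a character $\zeta$ of the lattice of curve classes, and operators $R_\alpha$ such that
\begin{equation}\label{roots}
Q_D\;=\;-\sum_{\alpha\in\Delta}(D,\alpha)\,\frac{\zeta(\alpha)q^\alpha}{1-\zeta(\alpha)q^\alpha}\,R_\alpha
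\end{equation}
as operators on $H$, for all $D$. Springer resolutions \cite{BMO} and hypertoric varieties \cite{MS} are examples. In this situation we absorb $\zeta$ into $q$, as is done with a sign character in \cite{MP}.

Let $\Lambda$ be the semigroup ring of effective curve classes, and let $\mm\subset\Lambda$ be the ideal of the point $q=1$. Let $\QHpol$ be the $\Lambda$-subalgebra of quantum cohomology generated by $H$. Let $M\subset\QHpol$ be the smallest $\Lambda$-submodule that contains $H$ and is closed under quantum multiplication by divisors. For a $\Lambda[\hbar]$-module $N$, write $N_1$ for the quotient of $N/\mm N$ by the annihilator of $\hbar$. The conjecture of McBreen and Proudfoot \cite[2.5]{MP} asserts that $H\to(\QHpol)_1$ is surjective with kernel $H'$.

\begin{theorem}\label{specialization}
If $Y$ has primitive roots, then $H\to M_1$ is surjective with kernel $H'$, so that $M_1\cong\IH$. In particular, the kernel of $H\to(\QHpol)_1$ contains $H'$, and the conjecture of McBreen and Proudfoot holds if $M=\QHpol$.
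\end{theorem}

\section{Conical resolutions}\label{sec:conical}
Throughout this section $Y$ is conical, and our goal is Theorem \ref{positivity}. We may assume that $X$ is singular.

\subsection{Flops}\label{sec:flops}
Namikawa constructs a $\cs$-equivariant deformation of $X$ over $H^2(Y;\C)$ whose fibers are smooth away from finitely many rational linear hyperplanes. He shows that each chamber of the real arrangement is the ample cone of a projective simultaneous symplectic resolution of this deformation \cite[Main Theorem \& Corollary 7]{Nam}. Restricting to a very general line through the origin, we obtain a function $t:\cX\to\A^1$ and, for each chamber $i$, a projective map $\pi_i:\cY_i\to\cX$. They have the following properties.
\begin{itemize}
\item The variety $\cX$ is normal and affine, $\cs$ contracts it to a point, and $t^{-1}(0)=X$.
\item Each $\cY_i$ is smooth over $\A^1$ with trivial canonical bundle. Its central fiber $Y_i$ is a conical symplectic resolution of $X$, and $H^1(\cY_i;\R)=H^1(Y_i;\R)=0$ \cite[2.5]{BPW}.
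\item Each $\pi_i$ is an isomorphism over $U:=\cX\smallsetminus\Sigma$, and $\cY_i\smallsetminus U$ has codimension at least two.
\end{itemize}
We write $+$ for the ample cone of $Y$, so that $Y_+=Y$, and $-$ for the opposite chamber.

A line bundle $\cL$ on $U$ extends uniquely to a line bundle $\cL_i$ on $\cY_i$. Fix a lattice $P\subset\Pic(U)$ that maps isomorphically to a subgroup of finite index in $H^2(Y;\Z)$. A curve in any $\cY_i$ then has a degree in the dual lattice $P^\vee$. Replacing $D$ by a multiple only replaces $Q_D(s)$ by $mQ_D(s^m)$, so we may assume that $D$ is the class of some $\cL\in P$ in the chamber $+$.

We will convolve Chow classes along the smooth varieties $\cY_i$, using refined Gysin maps \cite[Ch.~6 \& 16]{Ful}. Convolution is associative, and if one factor is supported over $\Sigma$, we regard the result as a class supported over $\Sigma$. Let $\Gamma_{ij}\subset\cY_i\times_\cX\cY_j$ be the closure of $U$. The complement of $U$ in the fiber product is $Y_i\times_\Sigma Y_j$, which has dimension at most $n$ by semismallness. It follows that $\Gamma_{ij}\circ\Gamma_{jk}=\Gamma_{ik}$ and that each $\pi_i$ is small. The cycle $\Gamma_{ij}$ induces the canonical isomorphism $R\pi_{j*}\R\cong\IC_\cX\cong R\pi_{i*}\R$. Restricting it to $t=0$, we see that $z\mapsto\Gamma_{+i}\circ z\circ\Gamma_{i+}$ identifies the algebra of Section \ref{sec:bbd} for $Y_i$ with $\sI$, compatibly with transposition.

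The line bundle $\cL_i\otimes\cL_j^{-1}$ on $\Gamma_{ij}$ is trivialized over $U$. Let $E_{ij}$ be the divisor of this trivialization, and put
$$e_{ij}:=\Gamma_{+i}\circ E_{ij}\circ\Gamma_{j+}\in\sI.$$

\begin{lemma}\label{defect}
We have $e_{ij}+e_{jk}=e_{ik}$. The element $e_{-+}$ is positive. If $i$ and $j$ share a wall and $D$ lies on the same side of it as $j$, then $e_{ij}$ is nonnegative.
\end{lemma}

\begin{proof}
Let $D_i:\IC_\cX\to\IC_\cX[2]$ be multiplication by $c_1(\cL_i)$. The cycle $e_{ij}$ induces the morphism $D_i-D_j$, and by Lemma \ref{unique} it is the only element of $\sI$ that does so. This gives the first statement, and the second is Theorem \ref{definite}.

For the third, choose a class in $P$ in the relative interior of the common wall. By the basepoint-free theorem, it defines contractions $\cY_i\to\cW\leftarrow\cY_j$ over $\cX$. Relative to $\cW$, both $\cL_j$ and $\cL_i^{-1}$ are ample. Theorem \ref{definite} shows that $D_i-D_j$ is induced by a cycle of the form $b^\dagger b$ on $Y_j\times_\cW Y_j$. The inclusion of this space in $Y_j\times_XY_j$ respects convolution and transposition, so $e_{ij}$ is nonnegative.
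\end{proof}

For $0\neq\beta\in P^\vee$, let $L_{i,\beta}$ be the pushforward of $[\Mbar_{0,2}(\cY_i,\beta)]^\vir$ to $Y_i\times_\Sigma Y_i$, which is a cycle of dimension $n$. Put
$$Q_i:=\sum_{\beta\neq0}(D,\beta)\,q^\beta\;\Gamma_{+i}\circ L_{i,\beta}\circ\Gamma_{i+}.$$
Our line is transverse to every hyperplane $\beta^\perp$, so the virtual class for $\cY_+$ is the reduced class for $Y$; see \cite[\S 4]{BMO} and \cite[Theorem 1]{MaP}. Hence $Q_+=Q_D$.

\subsection{Test curves}
We will compare the series $Q_i$ using a family of curves that does not depend on $i$. Since $\cX$ is affine, we must first enlarge it.

Let $\overline\cY$ be a smooth projective compactification of $\cY_+$, and let $U'\subset\overline\cY$ be the complement of the closure of $\pi_+^{-1}(\Sigma)$. Gluing $U'$ along $U$ gives varieties $\cX'\supset\cX$ and $\cY'_i\supset\cY_i$, with projective maps $\pi_i:\cY_i'\to\cX'$ that are isomorphisms away from $\Sigma$. They are separated, because $\cY'_+$ is open in $\overline\cY$ and is proper and surjective over $\cX'$. Extend a basis of $P$ to $U'$, and hence to each $\cY_i'$, so that complete curves still have degrees in $P^\vee$.

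Let $\cT$ be the tangent sheaf of $\cX'$, which is equal to $\pi_{i*}T_{\cY'_i}$ for every $i$. A {\bf test curve} is a map $f:\PP^1\to\cX'$ such that
$$f(0)\in\cX,\qquad f(\infty)\notin\Sigma,\qquad\text{and}\qquad\Hom(f^*\cT,\cO_{\PP^1})=0.$$
By semicontinuity, test curves form an open subset of the algebraic space $\Hom(\PP^1,\cX')$. A test curve has a unique lift $f_i$ to each $\cY'_i$. The map $f^*\cT\to f_i^*T_{\cY'_i}$ is generically an isomorphism, so $f_i^*T_{\cY'_i}$ has no nonzero map to $\cO_{\PP^1}$ and is therefore ample.

\begin{lemma}\label{existence}
For every $y\in\pi_+^{-1}(\Sigma)$, there is a test curve $f$ with $f_+(0)=y$.
\end{lemma}

\begin{proof}
The cone $\cX$ has canonical singularities, so $\Proj\C[\cX]$ underlies a klt log Fano pair \cite{Ko04} and is rationally connected \cite{Zh}. Its product with a line is birational to $\overline\cY$, which is thus rationally connected as well.

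Choose $c$ such that $t^c$ kills the cokernel of $\pi_+^*\cT\to T_{\cY_+}$. There is a very free curve $g:\PP^1\to\overline\cY$ with $g(0)=y$ \cite[IV.3.9]{Ko96}. After precomposing with a cover of $\PP^1$, we may assume that all summands of $g^*T_{\overline\cY}$ have degree at least $c+2$. Replace $g$ by a general deformation fixing $g(0)$. Then $g$ is transverse to $Y$ at $0$, and it meets the closure of $\pi_+^{-1}(\Sigma)$ nowhere else \cite[II.3.7]{Ko96}. Let $f:=\pi_+\circ g$. The map $f^*\cT\to g^*T_{\overline\cY}$ has torsion kernel, and its image contains the ample bundle $g^*T_{\overline\cY}(-c)$ of full rank. Hence $f$ is a test curve.
\end{proof}

Let $B$ be a connected scheme of finite type that is \'etale over the space of test curves. The number $k:=-\deg f^*K_{\cX'}$ is constant on $B$, and we put $N:=n+k$. Let $B^\circ\subset B$ be the locus of curves that miss $\Sigma$. It is smooth of dimension $N+1$, and it is a finite disjoint union of pieces $B^\circ_d$ indexed by degrees $d\in P^\vee$. Using evaluation at $0$, define
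$$B_i:=B\times_\cX\cY_i,$$
which contains $B^\circ$ as an open subset.

Let $M_{i,d}\to B$ be the stack of genus zero stable maps $(C,p_0,p_1,p_\infty)\to\cY'_i$ of degree $d$ whose stabilization in $\cX'$ is the given test curve, marked at $0,1,\infty$. Such a map consists of the lift $f_i$ together with trees of curves contracted by $\pi_i$. The stack $M_{i,d}$ is proper over $B$, because $\pi_i$ is projective. It is \'etale over the usual stack of stable maps, so it has a virtual class of dimension $N+1$. Over $B^\circ$ it is just $B^\circ_d$. Let $M_{i,d}^\circ\subset M_{i,d}$ be the open locus where $C$ is smooth. Since $f_i^*T_{\cY'_i}$ is ample, evaluation at any point of $\PP^1$ is a smooth map $M^\circ_{i,d}\to\cY'_i$ of relative dimension $k$.

\begin{lemma}\label{dimension}
The complement of $B^\circ$ in $B_i$ has dimension at most $N$.
\end{lemma}

\begin{proof}
The countably many spaces $M^\circ_{i,d}$ cover $B$. The locus in $B_i$ where $f(0)\in\Sigma$ is therefore covered by the spaces $M^\circ_{i,d}\times_{\cY_i}(Y_i\times_\Sigma Y_i)$, which have dimension at most $k+n$. Away from this locus, $B_i\to B$ is an isomorphism. The curves that meet $\Sigma$ come from the preimage of $\pi_i^{-1}(\Sigma)$ in $M^\circ_{i,d}\times\PP^1$, which has codimension at least two in a space of dimension $N+2$.
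\end{proof}

Let $G_{i,d}$ be the closure of $B^\circ_d$ in $B_i$, regarded as a cycle, and let $G_i:=\sum_dq^dG_{i,d}$. This is a finite sum. By Lemma \ref{dimension}, a class of dimension $N+1$ on $B_i$ is determined by its restriction to $B^\circ$. Therefore
\begin{equation}\label{G}
[M_{i,d}]^\vir\ \text{pushes forward to}\ G_{i,d},\qquad\text{and}\qquad G_i=G_+\circ\Gamma_{+i}.
\end{equation}

Consider the line bundle $\cA_i:=\ev_\infty^*\cL\otimes\cL_i^{-1}$ on $B_i$. For $f\in B^\circ$, the bundle $f^*\cL$ has a rational section with divisor supported at $1$, unique up to scale. The ratio of its values at $\infty$ and $0$ defines a trivialization $\tau$ of $\cA_i$ over $B^\circ$. Let $J_d$ be the divisor of $\tau$ on $G_{+,d}$, and let $J:=\sum_d q^dJ_d$. This is again a finite sum.

\subsection{The value at infinity}
The next lemma is where the different chambers are compared.

\begin{lemma}\label{key}
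For every chamber $i$, we have $J=G_+\circ(Q_i+e_{i+})$ as series of $N$-dimensional cycles on $B_+$.
\end{lemma}

\begin{proof}
We begin with the divisor relation of Lee and Pandharipande \cite{LP}, keeping track of supports. The definition of $\tau$ makes sense on the smooth stack of three-pointed nodal curves of genus zero with a line bundle, where it gives a rational section. Its order along a boundary divisor can be computed on a one-parameter family with smooth total space. Let $\cN$ be the line bundle, twisted by a multiple of $p_1$ so as to have degree zero. Suppose that the special fiber has components $C_0\ni p_0$ and $C_\infty\ni p_\infty$, and that $\cN$ has degree $e$ on $C_0$. Then $\cN\cong\cO(eC_\infty)$, so $\tau$ has order $e$. If $p_0$ and $p_\infty$ lie on the same component, the order is zero.

On a curve in $M_{i,d}$, a node separating $p_0$ from $p_\infty$ cuts off a tree that contains $p_0$ and no other marked point, and is contracted by $\pi_i$. We thus obtain a pseudo-divisor
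$$\Theta=\sum_{\beta\neq0}(D,\beta)\,\Theta_\beta$$
on $M_{i,d}$, where $\Theta_\beta$ is the boundary divisor on which the tree has degree $\beta$. Its line bundle is the pullback of $\cA_i$, and its section is $\tau$. By the splitting axiom \cite{Beh}, $\Theta_\beta\cdot[M_{i,d}]^\vir$ is the image under gluing of the refined intersection of $[M_{i,d-\beta}]^\vir\times[\Mbar_{0,2}(\cY_i,\beta)]^\vir$ with the diagonal of $\cY_i$.

Let $\xi$ be the refined intersection of $[M_{i,d}]^\vir$ and $[\Gamma_{i+}]$ over $\cY_i$. It has dimension $N+1$, and it lives on the source of the proper map
$$p:M_{i,d}\times_{\cY_i}\Gamma_{i+}\to B_+.$$
The pseudo-divisor $\Theta+E_{i+}$ has line bundle $p^*\cA_+$ and restricts to the section $\tau$ over $B^\circ$. Its support maps to the locus where $f(0)\in\Sigma$. This locus has dimension at most $N$, so $p_*\big((\Theta+E_{i+})\cdot\xi\big)$ is a well-defined cycle, and not merely a class. We compute it in two ways.

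First, pseudo-divisors commute with Gysin maps. By the splitting axiom and \eqref{G}, our cycle is
$$\sum_{\beta\neq0}(D,\beta)\;G_{i,d-\beta}\circ L_{i,\beta}\circ\Gamma_{i+}\;+\;G_{i,d}\circ E_{i+},$$
which is the coefficient of $q^d$ in $G_+\circ(Q_i+e_{i+})$.

Second, represent $\xi$ by the closure of $B^\circ_d$ plus a combination of integral substacks $V$ lying over the complement of $B^\circ$. The closure of $B_d^\circ$ maps birationally to $G_{+,d}$, so it contributes $J_d$. Each $V$ contributes the pushforward of the divisor of a rational section of $p^*\cA_+$. By Lemma \ref{dimension}, $\dim p(V)\leq N$. If the inequality is strict, the pushforward vanishes. Otherwise it is $[p(V)]$ times the degree of $p^*\cA_+$ on the generic fiber of $V\to p(V)$, and this degree is zero. Hence our cycle is $J_d$.
\end{proof}

To solve this equation for $Q_i$, we need to know that convolution with $G_+$ loses no information. Write $O(q)$ for any finite combination of monomials $q^\beta$ with $\beta$ a nonzero effective class on $Y$.

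\begin{lemma}\label{detect}
For each $a\in\{1,\ldots,r\}$, we can choose $B$, an $N$-dimensional subvariety $V_a\subset B_+$, and a degree $d_a$ such that, for all $b$, the coefficient of $[V_a]$ in $G_+\circ[Z_b]$ is $q^{d_a}\big(\delta_{ab}+O(q)\big)$.
\end{lemma}

\begin{proof}
By Lemma \ref{existence}, we can choose $B$ to contain a curve whose lift to $\cY'_+$ sends $0$ into the first projection of $Z_a$. Let $d_a$ be the degree of this lift. Then $M^\circ_{+,d_a}\times_{\cY_+}Z_a$ is nonempty of pure dimension $N$, and it maps injectively to $B_+$. Let $V_a$ be the closure of the image of one of its components, and let $f$ be the test curve underlying a general point of $V_a$.

By \eqref{G}, we may compute $G_{+,d}\circ[Z_b]$ using $[M_{+,d}]^\vir$. A stable map over $f$ has degree $d_a+\beta$ with $\beta$ effective, so only these degrees contribute to the coefficient of $[V_a]$. Moreover, if $\beta=0$, then the domain is smooth. Since $M_{+,d_a}$ is proper over $B$, it agrees with $M^\circ_{+,d_a}$ over a neighborhood of $f$. There the virtual class is the fundamental class and evaluation at $0$ is smooth. Thus $G_{+,d_a}\circ[Z_b]$ is the image of the reduced cycle $M^\circ_{+,d_a}\times_{\cY_+}Z_b$ under an injective map, and it contains $V_a$ with multiplicity $\delta_{ab}$.
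\end{proof}

\begin{proposition}\label{flop}
There are a polynomial $\delta=1+O(q)$ and a Laurent polynomial $\Psi$ with coefficients in $\sI$ such that $\delta\cdot(Q_i+e_{i+})=\Psi$ for every chamber $i$.
\end{proposition}

\begin{proof}
For each $a$, apply Lemma \ref{key} to the family in Lemma \ref{detect}, take the coefficient of $[V_a]$, and divide by $q^{d_a}$. This gives $r$ linear equations for the $r$ coordinates of $Q_i+e_{i+}$. The equations do not depend on $i$, their coefficients are Laurent polynomials, and their matrix is the identity plus $O(q)$. Let $\delta$ be the determinant, and multiply by the adjugate matrix.
\end{proof}

\begin{proposition}\label{conical}
Theorem \ref{positivity} holds for conical resolutions, with $Q_D(\infty)=e_{-+}$.
\end{proposition}

\begin{proof}
Substitute $q^d=s^{(D,d)}$ in Proposition \ref{flop}. The polynomial $\delta(s)$ has constant term $1$, so $\Psi(s)/\delta(s)$ is a rational function. Taking $i=+$, we see that its expansion at $0$ is $Q_D(s)$. Since $-D$ is ample on $\cY_-$, the same substitution takes $Q_-$ into $s^{-1}\sI[[s^{-1}]]$. Taking $i=-$, we see that the expansion at infinity is $e_{-+}+Q_-(s)$. The value at infinity is therefore $e_{-+}$, which is positive by Lemma \ref{defect}.
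\end{proof}

\section{Consequences}\label{sec:consequences}
We now deduce the general case of Theorem \ref{positivity}, and then Theorem \ref{specialization}.

\subsection{Arbitrary symplectic resolutions}
Let $Y\to X$ be any symplectic resolution, with relatively ample line bundle $\cL$. The analytic germ of $X$ at any point is isomorphic to the germ at the vertex of a conical symplectic variety. This is due to Namikawa and Odaka when $X$ is projective \cite[1.1]{NO}, and to Odaka in general \cite[1.3]{Od}. We use these results only in this subsection.

\begin{lemma}\label{local}
For each $x\in X$, there are a conical symplectic resolution $Y_0\to X_0$ and a common \'etale neighborhood $V$ of $x\in X$ and of the vertex $0\in X_0$, such that $Y$ and $Y_0$ are isomorphic over $V$. The isomorphism identifies a power of $\cL$ with an ample line bundle from $Y_0$.
\end{lemma}

\begin{proof}
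The results just quoted and Artin approximation \cite{Art} provide $X_0$ and $V$. Let $\rho:T\to X_0$ be any equivariant projective resolution, and let $F:=\rho^{-1}(0)$. Since $X_0$ has canonical singularities and $T$ is smooth, every crepant divisor over $V$ appears on $T_V$. Hence $Y_V\dashrightarrow T_V$ is an open embedding away from codimension two. The pullback $\cN$ of $\cL$ to $T_V$ therefore has the same section ring as $\cL$ has on $Y_V$.

The restriction map $H^2(T;\Z)\to H^2(F;\Z)$ is an isomorphism, so the Hodge structure on $H^2(T)$ is pure. The Hodge class $c_1(\cN|_F)$ thus lifts to a rational Hodge class on a smooth compactification of $T$. After passing to a power, it is the class of an equivariant line bundle $\cN_0$ on $T$. Since $R^1\rho_*\cO_T=0$, the exponential sequence shows that $\cN\cong\cN_0$ on $T_V$ after shrinking $V$.

By descent, the section ring of $\cN_0$ is finitely generated near $0$, and hence everywhere by equivariance. Let $Y_0$ be its $\Proj$. It agrees with $Y$ over $V$, so it is smooth and crepant over a neighborhood of $0$, and hence over all of $X_0$.
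\end{proof}

\begin{proof}[Proof of Theorem \ref{positivity}]
Reduced classes of contracted curves commute with \'etale base change on $X$. The isomorphism of Lemma \ref{local} need not preserve the symplectic forms, but this does not matter. Indeed, the top powers of two symplectic forms on $Y_V$ differ by a function on $V$. All but finitely many members of the pencil that they span are therefore nondegenerate along the fiber over $x$. The reduced obstruction theory varies algebraically with the form, so by deformation invariance the resulting top-dimensional cycle on the Steinberg variety is constant near this fiber.

Thus, after shrinking $V$ and replacing $D$ by a multiple, the pullback of $Q_D(s)$ to $V$ agrees with the pullback of the corresponding series for $Y_0$. Finitely many such $V$ cover $X$. The coefficients of a cycle, and its eigenvalues on stalks, can be read on this cover. The theorem now follows from Proposition \ref{conical}.
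\end{proof}

\subsection{Primitive roots}
Suppose that $Y$ is conical and satisfies \eqref{roots}. Let $\bar\sI$ be the image of $\sI\otimes\C$ in $\End(H)$. It is a quotient of a finite-dimensional $C^*$-algebra, so positivity makes sense in $\bar\sI$. It contains the operators $R_\alpha$, since these are multiples of coefficients of $Q_D$.

\begin{lemma}\label{casimir}
Each $R_\alpha$ is nonnegative, and $C:=\sum_{\alpha\in\Delta}R_\alpha$ is positive in $\bar\sI$.
\end{lemma}

\begin{proof}
By Proposition \ref{flop}, the right side of \eqref{roots} is the image of the rational function $\Psi/\delta$. Let $\theta\in P$ be a generic element of a chamber $i$. Substitute $q^d=s^{(\theta,d)}$ and evaluate at $s=0$. Using Proposition \ref{flop} for the chamber $i$, we obtain
$$e_{i+}=\sum_{(\theta,\alpha)<0}(D,\alpha)R_\alpha\;\in\;\bar\sI.$$
Now let the ray through $\theta$ cross $\alpha^\perp$ at a general point, from a chamber $j$ on the positive side to a chamber $i$. No two elements of $\Delta$ are proportional, so $(D,\alpha)R_\alpha=e_{i+}-e_{j+}=e_{ij}$. Either $i=j$, or the two chambers share a wall in $\alpha^\perp$. In both cases $R_\alpha$ is nonnegative by Lemma \ref{defect}. Finally, $\sum(D,\alpha)R_\alpha=e_{-+}$ is positive, and it is bounded above by a multiple of $C$.
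\end{proof}

\begin{proof}[Proof of Theorem \ref{specialization}]
Absorb $\zeta$ into $q$. Let $D_1,\ldots,D_m$ be equivariant lifts of a basis of $H^2(Y;\C)$, and put $z:=\sum z_kD_k$. The substitution $q^\beta=e^{(z,\beta)}$ identifies the completion of $\Lambda$ at $\mm$ with $\C[[z]]$. Each operator $D_k*$ has simple poles along the hyperplanes $(z,\alpha)=0$. However, the operator
$$A:=\sum_kz_k\,(D_k*)\;=\;z\cup\;-\;\hbar\sum_{\alpha\in\Delta}\frac{(z,\alpha)\,e^{(z,\alpha)}}{1-e^{(z,\alpha)}}\,R_\alpha$$
is regular, and it is congruent to $\hbar C$ modulo $z$.

Let $\hat M:=M\otimes_\Lambda\C[[z]]$, which embeds in a localization of $H\otimes\C[[z]]$ by flatness. For $a\in H$, both $Aa$ and $Aa-\hbar Ca$ lie in $\mm\hat M$. Thus $\hbar Ca$ vanishes in $\hat M/\mm\hat M=M/\mm M$, and $Ca$ vanishes in $M_1$. By Lemma \ref{casimir}, the image of $C$ is $H'$, so $H'$ maps to zero in $M_1$. For $a\in\IH$ we have $D_k*a=D_k\cup a\in H$. The image of $H$ in $M_1$ is therefore closed under multiplication by divisors, and hence is all of $M_1$.

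It remains to show that $\IH$ injects into $M_1$. Let $\hat H:=H[\hbar^{-1}][[z]]$. The operator $\hbar C$ vanishes on $\IH$ and is invertible on $H'[\hbar^{-1}]$. Applying Hensel's lemma to the characteristic polynomial of $A$, we obtain an idempotent $p$, polynomial in $A$, that lifts the projection onto $\IH[\hbar^{-1}]$. Each $D_k*$ commutes with $p$. Its residue along $(z,\alpha)=0$ is $\hbar(D_k,\alpha)R_\alpha$, so $R_\alpha$ acts on $p\hat H/(z,\alpha)p\hat H$. By Lemma \ref{casimir}, $R_\alpha$ is diagonalizable with constant eigenvalues. The eigenspaces with nonzero eigenvalue vanish modulo $z$, so they vanish by Nakayama's lemma. Thus the operators $D_k*$ have no poles on $p\hat H$, and they preserve it. It follows that $pM\subset p\hat H$. The composition
$$M\to p\hat H\to p\hat H/\mm\, p\hat H=\IH[\hbar^{-1}]$$
factors through $M_1$ and restricts to the inclusion on $\IH$.
\end{proof}

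\subsection{Comparison with previous work}\label{sec:comparison}
For a hypertoric variety, the roots are primitive and $\QHpol$ is generated by divisors \cite[3.5]{MP}. Theorem \ref{specialization} therefore recovers the main theorem of \cite{MP}. In that paper, the kernel is identified by writing down a spanning set and comparing Hilbert series. Here the same work is done by the positivity of $C$. For other resolutions with primitive roots, \cite[2.9]{MP} proposes a route to the inclusion of $H'$ in the kernel. That route needs a flatness hypothesis, and it needs the images of the root operators to span $H'$. Theorem \ref{main} supplies the spanning statement, and Theorem \ref{specialization} removes the flatness hypothesis.

The principle behind Proposition \ref{flop}, that quantum corrections cancel the change of cup product under a flop, goes back to the case of threefolds \cite{Mor,LR}. It was established for simple ordinary flops in \cite{LLW}, and McLean proved a related statement for birational projective Calabi--Yau manifolds \cite{McL}. Passing to a one-parameter deformation is the method of \cite{BMO}. Comparing two resolutions through curves in the singular variety is an idea borrowed from Kontsevich's motivic integration. Flop invariance alone says nothing about intersection cohomology; the link is the definiteness proved in the appendix.

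What our method does not control is the quantum product of two classes of higher degree. For this reason we do not prove the conjecture of \cite{MP} for the full ring $\QHpol$ when it is larger than $M$. Nor do we decide whether the ring structure found by Braden and Proudfoot in the hypertoric case \cite{BP} has an analogue for every conical symplectic resolution.

\appendix
\section{The cup product defect of a flop}
This appendix proves the positivity statement used in Lemma \ref{defect}. Sheaves have real coefficients, and $\IC$ is the constant sheaf in degree zero on the smooth locus.

\subsection{The statement}
Let $\cW$ be a normal quasi-projective variety of dimension $n+1$, with $n$ even. Let $t:\cW\to\A^1$ be a function with irreducible zero locus $W$. Let $\pi_\pm:\cY_\pm\to\cW$ be projective maps, and assume the following:
\begin{itemize}
\item The varieties $\cY_\pm$ are smooth over $\A^1$, and $H^1(\cY_+;\R)=0$.
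\item The maps $\pi_\pm$ are isomorphisms over $t\neq0$. They restrict to semismall birational maps $Y_\pm\to W$ on the central fibers.
\end{itemize}
Both maps are then small, and each is an isomorphism exactly over the smooth locus $U\subset\cW$. Let $\iota:\Sigma\to\cW$ be the inclusion of the complement. We identify both $R\pi_{\pm*}\R$ with $\cP:=\IC_\cW$. The restriction of $\cP$ to $W$ is the pushforward of the constant sheaf on $Y_+$, which splits as $\IC_W\oplus\,\cK$ with $\cK$ supported on $\Sigma$. Let $u:\cP\to\cK$ be restriction followed by projection.

We write $\dagger$ for the adjoint of a morphism with respect to Poincar\'e--Verdier duality. All shifts will be even, and we omit them when composing morphisms. For example, $u^\dagger:\cK\to\cP[2]$ is the Gysin map. By \cite[\S 8.6]{CG}, we have
$$\End(\cK)=H^{BM}_{2n}(Y_+\times_\Sigma Y_+)\qquad\text{and}\qquad\Hom(\cP,\cP[2])=H^{BM}_{2n}(\cY_+\times_\cW\cY_+),$$
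and pushforward from the first group to the second is $e\mapsto u^\dagger eu$.

\begin{lemma}\label{unique}
The map $e\mapsto u^\dagger eu$ is injective.
\end{lemma}

\begin{proof}
Its kernel is a quotient of $H^{BM}_{2n+1}(U)=H^1(U)=H^1(\cY_+)=0$.
\end{proof}

We will use two facts from Saito's theory.
\begin{itemize}
\item {\bf Weights:} For any variety $T$, the stalk cohomology $\cH^k(\IC_T)_y$ has weights at most $k$ \cite[\S 4.5]{Sa90}.
\item {\bf Hodge--Riemann:} Let $\mu$ be a projective map from a variety $T$ of even dimension $m$, and suppose that $R\mu_*\IC_T$ lies in perverse degrees $m-1$, $m$, and $m+1$. Then the part in degree $m$ is primitive, so it is polarized by Poincar\'e duality \cite[5.3.1]{Sa88}. In particular, consider its summand with a given strict support of dimension $m-2c$. If the general stalk has Hodge type $(c,c)$, then the duality form on this stalk is definite of sign $(-1)^c$.
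\end{itemize}
For $T=Y_+$, the second fact is the theorem of de Cataldo and Migliorini \cite{dCM}, and it gives definite forms on the local systems that make up $\cK$. An endomorphism of $\cK$ is {\bf positive} if it is self-adjoint with positive eigenvalues on each of them.

\begin{theorem}\label{definite}
Let $\cL$ be a line bundle on $U$, with extensions $\cL_\pm$ to $\cY_\pm$, and suppose that $\cL_+$ and $\cL_-^{-1}$ are ample over $\cW$. Let $D_\pm:\cP\to\cP[2]$ be multiplication by $c_1(\cL_\pm)$. Then $D_--D_+=u^\dagger eu$ for a positive element $e\in\End(\cK)$.
\end{theorem}

The proof takes place on the master space of Thaddeus \cite{Th}. The invertibility of $e$ was suggested by Braden's hyperbolic localization theorem \cite{Br} and its proof by Drinfeld and Gaitsgory \cite{DG}, although we use neither.

\subsection{The master space}
For $m\in\Z$, let $\cR_m:=\pi_{+*}\cL_+^m=\pi_{-*}\cL_-^m$. Define
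$$\mu:\MM:=\Proj_\cW\bigoplus_{k\geq0}\;\bigoplus_{|m|\leq k}\cR_m\,z^k\longrightarrow\cW,$$
where the grading is by $k$. This algebra is generated by $z$ and the two section rings $\bigoplus_k\cR_{\pm k}z^k$, so it is finitely generated. Thus $\MM$ is a variety of dimension $n+2$, the map $\mu$ is projective, and over $U$ it is a $\PP^1$-bundle.

\begin{lemma}\label{master}
The total spaces of $\cL_+$ and $\cL_-^{-1}$ are open subsets of $\MM$ with disjoint zero sections. They do not meet over $\Sigma$, and the complement $F$ of their union is mapped homeomorphically onto $\Sigma$.
\end{lemma}

\begin{proof}
We may assume that $\cW$ is affine. For $f\in\cR_k$ with $k>0$, the chart where $fz^k\neq0$ has coordinate ring $\bigoplus_{l\geq0}\Gamma\big((\cY_+)_f,\cL_+^{-l}\big)$. These charts glue to the total space of $\cL_+$. Likewise, the charts given by $f'\in\cR_{-k}$ glue to the total space of $\cL_-^{-1}$. Over $U$, the zero sections are the two disjoint sections of the $\PP^1$-bundle.

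A point in both total spaces lies over a point where some product $ff'\in\cR_k\cR_{-k}\subset\cO_\cW$ is nonzero. The set $F$ is the $\Proj$ of a quotient of $\cO_\cW[z]$, and it is identified with the common zero locus of these products. This is the locus near which no positive power of $\cL_+$ is trivial. By ampleness, it is $\Sigma$.
\end{proof}

Let $\cG:=R\mu_*\IC_\MM$. The zero sections $\cY_\pm$ lie in the smooth locus of $\MM$, so we have restriction maps $r_\pm:\cG\to\cP$. Their adjoints $r_\pm^\dagger:\cP\to\cG[2]$ are Gysin maps, and the self-intersection formula gives
\begin{equation}\label{gram}
r_+r_+^\dagger=D_+,\qquad r_-r_-^\dagger=-D_-,\qquad r_+r_-^\dagger=r_-r_+^\dagger=0.
\end{equation}
By Lemma \ref{master}, $\mu^{-1}(\Sigma)\smallsetminus F$ is a disjoint union of two line bundles. The Thom isomorphism therefore gives a distinguished triangle
\begin{equation}\label{triangle}
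\iota^*\cP[-2]\oplus\iota^*\cP[-2]\xrightarrow{\ (r_+^\dagger,\,r_-^\dagger)\ }\iota^*\cG\longrightarrow\IC_\MM|_F\longrightarrow.
\end{equation}

\begin{lemma}\label{factor}
There is a decomposition $\cG=(\cP\oplus\cP[-2])\oplus\cV$, orthogonal for Poincar\'e duality, in which $\cV$ is supported on $\Sigma$ and lies in perverse degree $n+2$. There are also maps $\sigma:\cP\to\cG$ and $\phi:\cK\to\cV[2]$ such that
$$\phi u=r_-^\dagger-r_+^\dagger+\sigma D_+\qquad\text{and}\qquad D_--D_+=-u^\dagger\phi^\dagger\phi u.$$
\end{lemma}

\begin{proof}
By the decomposition theorem, the unit map over $U$ extends to a map $\sigma:\cP\to\cG$. Since $\End(\cP)=\R$ and $\Hom(\cP,\cP[-2])=0$, we have $r_\pm\sigma=1$ and $\sigma^\dagger\sigma=0$. The Gram matrix of $(\sigma,r_+^\dagger):\cP\oplus\cP[-2]\to\cG$ is thus $\left(\begin{smallmatrix}0&1\\1&D_+\end{smallmatrix}\right)$, which is invertible. Hence this map splits, and its orthogonal complement $\cV$ is self-dual and supported on $\Sigma$.

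By semismallness, $\iota^*\cP$ lies in perverse degrees at most $n$. The support condition places $\IC_\MM|_F$ in perverse degrees at most $n+1$. By \eqref{triangle}, $\cV$ lies in perverse degrees at most $n+2$, and by self-duality it lies in degree exactly $n+2$.

Let $\theta:=r_-^\dagger-r_+^\dagger+\sigma D_+$. By \eqref{gram}, we have $\sigma^\dagger\theta=0$ and $r_+\theta=0$. Therefore $\theta$ maps to $\cV[2]$, and
$$\theta^\dagger\theta=(r_--r_++D_+\sigma^\dagger)\,\theta=r_-\theta=D_+-D_-.$$
Since $\cV$ is supported on $\Sigma$, the map $\theta$ factors through $\iota^*\cP=\iota^*\IC_W\oplus\,\cK$. The first summand lies in perverse degrees less than $n$, so it has no nonzero map to $\cV[2]$. Thus $\theta=\phi u$ for some $\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{definite}]
We must show that $e:=-\phi^\dagger\phi$ is positive. Let $x$ be a general point of a stratum $S\subset\Sigma$ of dimension $n-2c$, and let $y\in F$ be the point over $x$. The summands of $\cK$ and $\cV$ with strict support $\overline S$ have stalks
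$$K:=\cH^{2c}(\cP)_x=H^{2c}(\pi_\pm^{-1}(x))\qquad\text{and}\qquad V:=\cH^{2c+2}(\cV)_x.$$
The fibers $\pi_\pm^{-1}(x)$ have dimension at most $c$, so $K$ has type $(c,c)$ and is killed by $D_+$. The triangle \eqref{triangle} gives an exact sequence of mixed Hodge structures
$$\cH^{2c+1}(\IC_\MM)_y\longrightarrow K(-1)\oplus K(-1)\xrightarrow{\ (r_+^\dagger,\,r_-^\dagger)\ }\cH^{2c+2}(\cG)_x\longrightarrow\cH^{2c+2}(\IC_\MM)_y.$$
The last term vanishes by the support condition, since the copy of $S$ in $F$ has codimension $2c+2$ in $\MM$. The first map vanishes, since its source has weights at most $2c+1$ and its target is pure of weight $2c+2$. The middle map is therefore an isomorphism.

This has two consequences. First, the map $\phi:K\to V$ takes $v$ to $r_-^\dagger v-r_+^\dagger v$, so it is injective. Second, $V$ has type $(c+1,c+1)$. By Lemma \ref{factor}, the Hodge--Riemann relations apply to $\mu$, so the form on $V$ is definite of sign $(-1)^{c+1}$. The form on $K$ is definite of sign $(-1)^c$, and for nonzero $v\in K$ we have
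$$(-1)^c\,(ev,v)=(-1)^{c+1}\,(\phi v,\phi v)>0.$$
Thus the self-adjoint operator $e$ has positive eigenvalues on $K$.
\end{proof}

{\small
\begin{thebibliography}{BMO}
\bibitem[Art]{Art} M.~Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES \textbf{36} (1969).
\bibitem[Beh]{Beh} K.~Behrend, \emph{Gromov--Witten invariants in algebraic geometry}, Invent. Math. \textbf{127} (1997).
\bibitem[BM]{BM} W.~Borho and R.~MacPherson, \emph{Partial resolutions of nilpotent varieties}, Ast\'erisque \textbf{101--102} (1983).
\bibitem[BMO]{BMO} A.~Braverman, D.~Maulik, and A.~Okounkov, \emph{Quantum cohomology of the Springer resolution}, Adv. Math. \textbf{227} (2011).
\bibitem[BP]{BP} T.~Braden and N.~Proudfoot, \emph{The hypertoric intersection cohomology ring}, Invent. Math. \textbf{177} (2009).
\bibitem[BPW]{BPW} T.~Braden, N.~Proudfoot, and B.~Webster, \emph{Quantizations of conical symplectic resolutions I}, Ast\'erisque \textbf{384} (2016).
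\bibitem[Br]{Br} T.~Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups \textbf{8} (2003).
\bibitem[CG]{CG} N.~Chriss and V.~Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.
\bibitem[Dan]{Dan} I.~Danilenko, \emph{Quantum differential equation for slices of the affine Grassmannian}, arXiv:2210.17061.
\bibitem[dCM]{dCM} M.~de Cataldo and L.~Migliorini, \emph{The hard Lefschetz theorem and the topology of semismall maps}, Ann. Sci. \'Ecole Norm. Sup. \textbf{35} (2002).
\bibitem[DG]{DG} V.~Drinfeld and D.~Gaitsgory, \emph{On a theorem of Braden}, Transform. Groups \textbf{19} (2014).
\bibitem[Ful]{Ful} W.~Fulton, \emph{Intersection theory}, second ed., Springer, 1998.
\bibitem[IKR]{IKR} A.~Ilin, J.~Kamnitzer, and L.~Rybnikov, \emph{Gaudin models and moduli space of flower curves}, arXiv:2407.06424.
\bibitem[Kal]{Kal} D.~Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. \textbf{600} (2006).
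\bibitem[KMP]{KMP} J.~Kamnitzer, M.~McBreen, and N.~Proudfoot, \emph{The quantum Hikita conjecture}, arXiv:1807.09858.
\bibitem[Ko96]{Ko96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem[Ko04]{Ko04} J.~Koll\'ar, \emph{Seifert $G_m$-bundles}, arXiv:math/0404386.
\bibitem[LLW]{LLW} Y.-P.~Lee, H.-W.~Lin, and C.-L.~Wang, \emph{Flops, motives, and invariance of quantum rings}, Ann. of Math. \textbf{172} (2010).
\bibitem[LP]{LP} Y.-P.~Lee and R.~Pandharipande, \emph{A reconstruction theorem in quantum cohomology and quantum $K$-theory}, Amer. J. Math. \textbf{126} (2004).
\bibitem[LR]{LR} A.-M.~Li and Y.~Ruan, \emph{Symplectic surgery and Gromov--Witten invariants of Calabi--Yau 3-folds}, Invent. Math. \textbf{145} (2001).
\bibitem[MaP]{MaP} D.~Maulik and R.~Pandharipande, \emph{Gromov--Witten theory and Noether--Lefschetz theory}, Clay Math. Proc. \textbf{18} (2013).
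\bibitem[McL]{McL} M.~McLean, \emph{Birational Calabi--Yau manifolds have the same small quantum products}, Ann. of Math. \textbf{191} (2020).
\bibitem[MO]{MO} D.~Maulik and A.~Okounkov, \emph{Quantum groups and quantum cohomology}, Ast\'erisque \textbf{408} (2019).
\bibitem[Mor]{Mor} D.~Morrison, \emph{Beyond the K\"ahler cone}, arXiv:alg-geom/9407007.
\bibitem[MP]{MP} M.~McBreen and N.~Proudfoot, \emph{Intersection cohomology and quantum cohomology of conical symplectic resolutions}, arXiv:1410.6240.
\bibitem[MS]{MS} M.~McBreen and D.~Shenfeld, \emph{Quantum cohomology of hypertoric varieties}, Lett. Math. Phys. \textbf{103} (2013).
\bibitem[Nam]{Nam} Y.~Namikawa, \emph{Poisson deformations and birational geometry}, arXiv:1305.1698.
\bibitem[NO]{NO} Y.~Namikawa and Y.~Odaka, \emph{Canonical torus action on symplectic singularities}, arXiv:2503.15791.
\bibitem[Od]{Od} Y.~Odaka, \emph{Symplectic singularity as hyperK\"ahler cone}, arXiv:2610.35510.
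\bibitem[Ok]{Ok} A.~Okounkov, \emph{On the crossroads of enumerative geometry and geometric representation theory}, arXiv:1801.09818.
\bibitem[OP]{OP} A.~Okounkov and R.~Pandharipande, \emph{Quantum cohomology of the Hilbert scheme of points in the plane}, Invent. Math. \textbf{179} (2010).
\bibitem[Sa88]{Sa88} M.~Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS \textbf{24} (1988).
\bibitem[Sa90]{Sa90} M.~Saito, \emph{Mixed Hodge modules}, Publ. RIMS \textbf{26} (1990).
\bibitem[Th]{Th} M.~Thaddeus, \emph{Geometric invariant theory and flips}, J. Amer. Math. Soc. \textbf{9} (1996).
\bibitem[Zh]{Zh} Q.~Zhang, \emph{Rational connectedness of log $\mathbb{Q}$-Fano varieties}, J. Reine Angew. Math. \textbf{590} (2006).
\end{thebibliography}}

\end{document}
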